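# A Lagrangian Whitney Trick and the Stable Morse Number

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $N$ be a closed connected manifold of dimension at least four. We determine the least number of transverse intersections between the zero section of $T^*N$ and a Hamiltonian image of it. This number is the stable Morse number of $N$, and it depends only on the simple homotopy type. The same holds for cobordisms. In particular the $s$-cobordism theorem is true for Lagrangian intersections in dimensions four and five. We degenerate the intersection until it is a graph. Along a graph the Morse index can be changed at no cost, and a Whitney disc can be replaced by a subcritical isotropic ribbon.

## 1 Introduction

Let $N$ be a compact connected smooth $n$-manifold with $\partial N=\partial_-N\sqcup\partial_+N$, where either part may be empty. Put $\pi=\pi_1(N)$. Fix $h\colon N\to[0,1]$ with $h^{-1}(0)=\partial_-N$, $h^{-1}(1)=\partial_+N$ and no critical points on the boundary. We consider Lagrangians $L$ obtained from the graph of $dh$ by Hamiltonian isotopies with compact support in $T^*(\operatorname{int}N)$. When $N$ is closed these are the Hamiltonian images of the zero section. We define three numbers.

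- $m(N)$ is the least number of points in which such an $L$ meets the zero section transversely.
- The *stable Morse number* $\mu(N)$ is the least number of critical points of a Morse function on some $N\times\mathbb R^l$ which equals $h+Q$ outside a compact subset of the interior. Here $Q$ is a non-degenerate quadratic form.
- $\nu(N)$ is the least total rank of a finite based free $\mathbb Z\pi$-complex which is simple homotopy equivalent to $C_*(N,\partial_-N;\mathbb Z\pi)$.

Every such $L$ has a generating function of the above form ([LS], [Si], [EG]). Its Morse complex has, up to a shift, the simple homotopy type of $C_*(N,\partial_-N;\mathbb Z\pi)$ (see [EG]). Hence
$$\nu(N)\le\mu(N)\le m(N).\tag{1}$$
Graphs of differentials show that $m(N)$ is at most the ordinary Morse number. The strong form of Arnold's conjecture says that this upper bound is sharp. We prove that the lower bound is the sharp one.

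**Main Theorem.** *If $n\ge4$ then $m(N)=\mu(N)=\nu(N)$.*

Damian [Da] found closed manifolds whose stable Morse number is smaller than their Morse number, so the strong conjecture fails for those. The theorem also applies in the dimensions where the smooth Whitney trick fails.

**Corollary 1.1.** *Let $n\ge4$. The graph of $dh$ can be moved off the zero section by a compactly supported Hamiltonian isotopy if and only if $C_*(N,\partial_-N;\mathbb Z\pi)$ is acyclic with zero Whitehead torsion.*

**Proof.** The condition says that $\nu(N)=0$. ∎

This applies to Donaldson's non-trivial five-dimensional $h$-cobordism [Do], and to a Mazur manifold [Ma] with a ball removed. In both cases every function equal to $h$ near the boundary has critical points.

**Corollary 1.2.** *If $N$ is a closed simply connected $4$-manifold then $m(N)=2+b_2(N)$.*

**Proof.** The homology is free and $\mathrm{Wh}(1)=0$. So the chain complex is simple homotopy equivalent to its homology. ∎

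For Morse functions the corresponding statement contains the smooth four-dimensional Poincaré conjecture.

Kragh [Kr] and Abouzaid [Ab] proved that a closed connected exact Lagrangian $K\subset T^*N$, with $N$ closed, is homotopy equivalent to $N$. By [AK] the equivalence is simple. This gives the following.

**Corollary 1.3.** *If $n\ge4$ then any such $K$ has a Hamiltonian image which meets it transversely in exactly $m(N)$ points.*

**Proof.** We have $\nu(K)=\nu(N)$. Apply the Main Theorem to $K$ and rescale the isotopy into a Weinstein neighborhood. ∎

The problem of comparing Lagrangian intersections with stable Morse theory goes back to Eliashberg and Gromov [EG]. Fukaya [Fu] proposed that Floer homology and its torsion should be the only obstructions to disjoining Lagrangians, and Corollary 1.1 confirms this for graphs. Eliashberg and Murphy [EMu] have a Whitney trick for Lagrangian double points, but it requires a loose Legendrian end, which we do not have. For fixed points of Hamiltonian diffeomorphisms the Morse number bound was recently disproved in dimension twelve [O2].

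**Remark 1.4.** The nearby Lagrangian conjecture is now known to fail in high dimensions [O1]. We do not decide it in any new case. We also leave $m(N)$ undetermined for $n=3$, where the ribbons of Section 5 are no longer subcritical.

In Section 2 we describe pairs of Lagrangians locally by functions. If all critical values of such a function coincide, then we may replace it by any function with the same boundary behavior. Section 3 introduces the space which records the formal data. In Section 4 we treat critical points of two adjacent indices and show that the indices can be shifted. This removes the non-commutative difficulties which $1$-handles cause in Morse theory. Section 5 uses Gromov's $h$-principle to enlarge a local description by product handles. In Section 6 these handles provide the arcs for handle slides and the discs for Whitney moves. The main argument is in Section 7, and it can be read directly after the statement of Proposition 6.3. The algebra it needs is in Appendix A.

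## 2 Charts and Pinched Blocks

In this section we set up the local descriptions. From now on $n\ge4$. We put $M=T^*(\operatorname{int}N)$ with Liouville form $\lambda$. We write $L_0$ for the zero section and $L_1$ for the Lagrangian which we move, and we let $F$ be a primitive of $\lambda|_{L_1}$.

**Definition 2.1.** A **chart** consists of an $n$-manifold $U$, a function $f\colon U\to\mathbb R$, an open set $O\subset T^*U$ and a symplectic embedding $\Phi\colon O\to M$ such that
$$\Phi^{-1}(L_0)=O\cap U,\qquad \Phi^{-1}(L_1)=O\cap\operatorname{graph}(df).$$
The chart **covers** $q\in U$ if $O$ contains the segment $\sigma_q=\{t\,df_q\mid 0\le t\le1\}$.

The covered points form an open set. On this set we define the *action*
$$A(q)=F(\Phi(df_q))-\int_{\sigma_q}\Phi^*\lambda .$$
Stokes' theorem, applied to the segments over a path, shows that $A-f$ is locally constant.

Let $f_t$ be a deformation of $f$ supported in a compact set $Y$, with $df_t(Y)\subset O$. Replacing the graph of $df$ over $Y$ by that of $df_t$ gives an exact isotopy of $L_1$ through embedded Lagrangians. It is therefore induced by a Hamiltonian isotopy supported in $\Phi(O)$. We keep $F$ fixed outside the modified piece. Then $A-f_t$ is independent of $t$ at every point which stays covered.

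**Definition 2.2.** A **block** is a compact $n$-manifold $W$ with corners, with faces $\partial_-W$, $\partial_+W$ and $\partial_vW$, together with a vector field $X$ near $\partial W$. The field enters through $\partial_-W$, exits through $\partial_+W$ and is tangent to $\partial_vW$. Its orbits in $\partial_vW$ run from $\partial_-W$ to $\partial_+W$.

A function $g$ on $W$ is **admissible** if $Xg>0$ near $\partial W$. It is **pinched** if in addition $\pm g>0$ on $\partial_\pm W$ and all its critical values are $0$.

An isomorphism of blocks is a diffeomorphism which preserves the faces and the oriented orbits near the boundary. If $X$ is defined on all of $W$, we let $S(X)$ be the compact set of points whose full orbit stays in $W$. The next lemma is the usual construction of a Lyapunov function (compare [Cn]).

**Lemma 2.3.** *There is a pinched function $f$ with critical set $S(X)$ and with $Xf>0$ elsewhere.*

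**Proof.** Let $q\notin S(X)$, and suppose that its forward orbit exits. Take a thin flow box around this orbit, beginning just before $q$. Multiply a bump function of the transverse variables by a non-decreasing function of time which vanishes at the start of the box. This gives a function $f_q$ which vanishes near $S(X)$, with $Xf_q\ge0$ and $Xf_q(q)>0$. The case where the backward orbit exits is symmetric.

A countable sum of such functions with rapidly decreasing positive coefficients is smooth, is flat along $S(X)$, and has $Xf>0$ elsewhere. To get the signs, add a large multiple of a function which is non-decreasing along $X$, supported in collars of $\partial_\pm W$, and equal to $\pm1$ on $\partial_\pm W$. ∎

**Lemma 2.4.** *Suppose that a chart covers a block $W\subset U$ on which $f$ is pinched. Let $g$ be any admissible function on $W$. Then $f$ can be deformed as above so that it equals $\eta g$ on a covered copy of $W$, for some $\eta>0$, and has no other critical points near $W$.*

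**Proof.** Extend $X$ slightly beyond $W$, and over $W$, so that $Xf>0$ at all regular points. For small $\varepsilon$ the set $W_\varepsilon=W\cap\{|f|\le\varepsilon\}$ is a block, and sliding along orbits identifies it with $W$.

Put $C=W\cap f^{-1}(0)$. On $f^{-1}(0)$ choose a cut-off function $0\le\kappa\le1$ which equals $1$ exactly on $C$ and is supported in a small covered neighborhood of $C$. Extend it to $\{|f|\le\delta\}$ so that $\kappa=1$ on $W$ and $X\kappa=0$. For $\varepsilon\ll\delta$ choose $\psi\colon\mathbb R\to[-\delta,\delta]$ supported in $(-\delta,\delta)$, with $\psi(t)=t$ for $|t|\le\varepsilon$ and $-\delta\le\psi'<1$ for $|t|>\varepsilon$. Define
$$f_t=f-t\kappa\psi(f),\qquad\text{so that}\qquad df_t=(1-t\kappa\psi'(f))\,df-t\psi(f)\,d\kappa .$$
Over the support of the deformation these covectors lie within $O(\delta)$ of the segments $\sigma_q$. So they lie in $O$ when $\delta$ is small. The function $f_1$ vanishes on $W_\varepsilon$, and outside $W_\varepsilon$ we have $Xf_1=(1-\kappa\psi'(f))Xf>0$.

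Transport $g$ to $W_\varepsilon$ and extend it slightly, keeping $Xg>0$. Let $\theta$ be a cut-off function supported in the domain of the extension and equal to $1$ near $W_\varepsilon$. Consider $f_1+\eta\theta g$. Outside $W_\varepsilon$, at points near which $\theta=1$, both terms increase along $X$. On the rest of the support of $\theta$ the function $Xf_1$ has a positive lower bound. So any small $\eta>0$ works. ∎

## 3 The Space of Framed Paths

In this section we define the group over which our chain complexes are taken. Let $\operatorname{Fr}(L_i)$ be the frame bundle of $L_i$. Let $\operatorname{Fr}(M)$ be the space of bases of Lagrangian subspaces in $TM$. Define
$$E=\{\gamma\colon[0,1]\to\operatorname{Fr}(M)\mid \gamma(0)\in\operatorname{Fr}(L_0),\ \gamma(1)\in\operatorname{Fr}(L_1)\},\qquad \mathcal P=E/GL_n(\mathbb R).$$
A chart which covers $W$ defines an equivariant map
$$b\colon\operatorname{Fr}(W)\to E .$$
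It sends a frame to its images under the Lagrangian embeddings $\Phi\circ(t\,df)$ for $t\in[0,1]$. We call the induced map $W\to\mathcal P$ the **marking**. All our markings will land in one path component of $\mathcal P$, and we denote the fundamental group of this component by $\Pi$.

A Hamiltonian isotopy of $L_1$ induces an equivariant homotopy equivalence between the spaces $E$, by appending the trace of the isotopy to each path. In Lemma 2.4 the block $W_\varepsilon$ stays covered throughout, so the homotopy class of the marking is preserved.

We need one more equivalence. Fix a compatible almost complex structure $J$ on $M$. Let $\gamma\in E$ end at the frame $(e_1,\dots,e_n)$. Let $v\in J(TL_1)$ be the vector with $\omega(e_i,v)=0$ for $i<n$ and $\omega(e_n,v)=1$. Define $T^{\pm}\gamma$ to be $\gamma$ followed by the path
$$(e_1,\dots,e_{n-1},\ \cos(\pi t)e_n\pm\sin(\pi t)v),\qquad t\in[0,1].$$
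The maps $T^\pm$ are mutually inverse $GL_{n-1}(\mathbb R)$-equivariant homotopy equivalences. The projection $E/GL_{n-1}(\mathbb R)\to\mathcal P$ has fiber homotopy equivalent to $S^{n-1}$, so it is bijective on $\pi_0$ and $\pi_1$. Thus $T^\pm$ permutes the components of $\mathcal P$ and identifies their fundamental groups.

## 4 Changing the Index

In this section we specialize to blocks for which $S(X)$ is a graph.

Let $2\le k\le n-1$. A **block of index $k$** is a block on which $X$ is gradient-like, in the sense of [Mi], for an admissible Morse function with two critical levels. The *lower* critical points have index $k-1$ and value $-1$. The *upper* ones have index $k$ and value $1$. The middle level contains the framed descending spheres $A_i\cong S^{k-1}$ of the upper points and the framed ascending spheres $B_j\cong S^{n-k}$ of the lower points. We require these to be transverse. Then $S=S(X)$ is a bipartite graph with one edge for each point of $A_i\cap B_j$.

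**Definition 4.1.** We say that $L_1$ **carries** such a block $W$ if $L_0\cap L_1$ is a finite union of points and arcs, and there is a chart covering $W$ such that

- $f$ is as in Lemma 2.3,
- $A-f$ is constant on $W$, and
- the marking lands in one component of $\mathcal P$.

A **move** passes from one carried block to another. It may involve a Hamiltonian isotopy of $L_1$, which must be stationary near the intersections outside $S$. Afterwards $L_0\cap L_1$ must consist of these intersections and the new graph.

Orient the descending discs, and lift the images of the critical points to the universal cover of the component of $\mathcal P$. Each edge then has an incidence sign and a label in $\Pi$. Summing gives the **matrix** of $W$ over $\mathbb Z\Pi$, with a row for each upper vertex and a column for each lower vertex.

Suppose we change $X$ in the interior of $W$ to another field of the same kind. By Lemmas 2.3 and 2.4 this is a move.

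A block is **reduced** if its middle level $P$ is the plumbing of the tubes $S^{k-1}\times D^{n-k}$ and $D^{k-1}\times S^{n-k}$ around the spheres. We record three elementary facts.

1. *Any neighborhood of $S$ contains a reduced block on which $f$ is pinched.* Take the closure of the union of the orbits through a thin plumbing, and intersect it with $\{|f|\le\varepsilon\}$. These sets shrink to $S$, because $f\neq0$ on the stable and unstable manifolds outside $S$.

2. *A reduced block is a $1$-handlebody*, that is, a regular neighborhood of a graph. It consists of one ball for each critical point, and these are joined along one $(n-1)$-disc for each edge.

3. *A reduced block, with its handles, is determined up to isomorphism by the graph, two signs on each edge, and the cyclic order of the edges at each vertex whose sphere is a circle.* Indeed, the plumbing is specified by disjoint discs in the spheres and an element of $O(k-1)\times O(n-k)$ for each edge, and only the isotopy class of these data matters. The first of the two signs is the incidence sign.

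**Proposition 4.2.** *Suppose that $L_1$ carries a block of index $k$, and let $2\le k'\le n-1$. After some moves $L_1$ carries a reduced block of index $k'$ with the same graph, incidence signs and labels. If $k'=2$ we may prescribe the cyclic orders at the upper vertices.*

Here labels are compared using the isomorphisms of Section 3.

**Proof.** Assume that $W$ is reduced. Choose cyclic orders at the vertices which do not have one. Plumbing annuli according to the graph, its signs and these orders gives a surface, possibly non-orientable. This defines a reduced *three-dimensional* block $(W^3,X_0)$ of index $2$. Let $g_0$ be a function on it as in Lemma 2.3. On $W^3\times\mathbb R^{n-3}$ put
$$Q_k=\tfrac12\bigl(-y_1^2-\dots-y_{k-2}^2+y_{k-1}^2+\dots+y_{n-3}^2\bigr),\qquad g_k=g_0+Q_k,\qquad X_k=X_0+\nabla Q_k .$$
The zeros of $X_k$ have indices $k-1$ and $k$, and the graph is $S\times\{0\}$. With suitable orientations the signs are unchanged. By facts 1 and 3 a small reduced block around this graph is isomorphic to $W$, and $g_k$ is pinched on it. So by Lemma 2.4 we may assume that the function of the chart is $\eta g_k$.

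Let $y$ be one of the coordinates $y_j$, let $p$ be its momentum, and let $\frac c2y^2$ be the corresponding term of $\eta g_k$. The shear
$$(y,p)\mapsto(y',p)=(y-2p/c,\ p)$$
is symplectic. It fixes the line $p=0$ and takes the line $p=cy$ to the line $p=-cy'$. Composing with it gives a new chart near $S$ for *the same pair of Lagrangians*, and the new function is $\eta g_{k\pm1}$. This chart covers a neighborhood of $S$. The action is constant on $S$, since it equals $F$ there. So by fact 1, $L_1$ carries a reduced block of index $k\pm1$.

To compare the markings, use frames along $S$ whose last vector is $\partial_y$ and whose other vectors are tangent to $\{y=0\}$. The other vectors follow the same path in both charts. In the old coordinates the last vector follows $(1,tc)$ for the old chart and $(1-2t,-tc)$ for the new one. The second path is homotopic to the first followed by a half turn. So the two markings differ by $T^{\pm}$, and the labels agree.

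Repeating this step we reach any $k'$. To prescribe the orders at the upper vertices, first go to index $3$, which is allowed because $n\ge4$. There the upper spheres are two-dimensional, so their cyclic orders are ours to choose when we return to index $2$. ∎

## 5 Attaching Product Handles

In this section we enlarge a chart without moving the Lagrangians. We use two $h$-principles, for which we refer to [Gr] and [EMi].

- **(H1)** (Smale–Hirsch.) Let $V$ be a compact $n$-manifold built from handles of index less than $n$, and let $L$ be an $n$-manifold. Immersions $V\to L$ are weakly equivalent to fiberwise isomorphisms $TV\to TL$. Restriction of immersions to a sub-handlebody is a Serre fibration.

- **(H2)** (Gromov.) Let $R$ be a cube of dimension less than $n$. Suppose that an isotropic immersion into $M$ is given near $\partial R$, and that $\lambda$ pulls back to an exact form there. Then any extension of its differential to an isotropic monomorphism $TR\to TM$ is homotopic, relative to $\partial R$, to the differential of an isotropic immersion.

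The exactness assumption lets us lift the boundary data to $M\times\mathbb R$. So (H2) is a case of the relative $h$-principle for isotropic immersions into contact manifolds.

Let $W$ be a reduced block with middle level $P$, so that $\partial_vW=\partial P\times[-1,1]$. Attach a handle $H=D^m\times D^{n-1-m}$ to $\partial P$, where $m\in\{1,2\}$. Put
$$W^+=W\cup(H\times[-1,1]),$$
and extend $X$ in the interval direction. This is a block with the same graph.

**Proposition 5.1.** *Suppose that $L_1$ carries $W$ and that $W^+$ is a $1$-handlebody. Suppose also that $b$ extends to an equivariant map $b^+\colon\operatorname{Fr}(W^+)\to E$. Then $L_1$ carries $W^+$, with the marking induced by $b^+$ up to homotopy.*

**Proof.** Parametrize $\partial_vW$ so that $f=0$ on $\partial P\times\{0\}$. Extend $f$ to an open manifold $U^+\supset W^+$ so that it increases along $X$ on the new part and vanishes on $H\times\{0\}$. Let $\Delta\subset H\times\{0\}$ be the core disc and put $C=W\cap f^{-1}(0)$. In $T^*U^+$ consider
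$$K=\bigcup_{q\in C}\sigma_q\qquad\text{and the ribbon}\qquad R=\bigcup_{q\in\Delta}\sigma_q\cong\Delta\times[0,1].$$
Since $f|_\Delta=0$, the ribbon is isotropic. Its dimension is $m+1\le3<n$. The embedding $\Phi$ is given near $K$, and we extend it over $R$ in three steps.

*Step 1: the two ends.* The chart gives embeddings $j_i\colon W\to L_i$. The map $b^+$ extends their differentials to bundle maps $b_i^+\colon TW^+\to TL_i$. We claim that $j_i$ extends to an embedding of $W^+$ whose differential is homotopic to $b^+_i$ relative to $W$.

By (H1) there is an immersion $j$ with these properties. For $n\ge4$ a generic one-parameter family of immersed graphs has no double points. Shrinking a $1$-handlebody towards its spine, we get two consequences. Every immersion of it is regularly homotopic to an embedding. Every regular homotopy between two embeddings can be deformed to an isotopy, relative to its ends.

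So choose a regular homotopy from $j$ to an embedding $j'$ of $W^+$. Deform its restriction to $W$ to an isotopy. Run this isotopy backwards and extend it, starting at $j'$. We end at an embedding $j''$ which equals $j_i$ on $W$. The path from $j$ to $j''$ restricts to a contractible loop on $W$. By the fibration property $j''$ is regularly homotopic to $j$ relative to $W$. This proves the claim.

We apply the claim to a slight enlargement of $W$. Since $2+1<n$, we may assume that the images of $\Delta$ miss $L_0\cap L_1$. The relative Weinstein neighborhood theorem then extends $\Phi$ to neighborhoods of $\Delta\times\{0\}$ and $\Delta\times\{1\}$, taking the zero section to $L_0$ and the graph of $df$ to $L_1$. Thus $\Phi$ is a symplectic embedding near $K\cup\partial R$.

*Step 2: the ribbon.* The paths in $b^+$ give Lagrangian monomorphisms along $R$ on the tangent spaces of the graphs of $t\,df$. Up to a contractible choice this is a fiberwise symplectic isomorphism
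$$T(T^*U^+)|_R\to TM.\tag{2}$$
By Step 1 we may assume that it equals $d\Phi$ near $\partial R$.

If $m=2$ then $\partial R$ is a $2$-sphere, so the closed form $\Phi^*\lambda|_R$ is exact near it. If $m=1$ then the integral of $\Phi^*\lambda$ over $\partial R$ is the difference between the actions at the two ends of $\Delta$. This is zero, because $f$ vanishes at both ends and $A-f$ is constant on $W$. So (H2) extends $\Phi|_{\partial R}$ to an isotropic immersion of $R$.

The sets $L_0$, $L_1$ and $\Phi(K)$ are finite unions of submanifolds of dimension at most $n$, and $3+n<2n$. A collar of $\partial R$ is already embedded and meets these sets only along $\partial R$. By small Hamiltonian perturbations of small pieces of the interior, we make $R$ embedded with its interior disjoint from all three sets.

*Step 3: the neighborhood.* Follow (2) along the homotopy in (H2). This identifies the symplectic normal bundles of $R$ in $T^*U^+$ and in $M$, compatibly with $d\Phi$ near $\partial R$. The relative isotropic neighborhood theorem extends $\Phi$ to a symplectic map near $K\cup R$. It is injective on this compact set, so it embeds a neighborhood of it. When the neighborhood is small, the preimages of $L_0$ and $L_1$ are the zero section and the graph.

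We have obtained a chart which covers $C\cup\Delta$. It therefore covers the copy of $W^+$ obtained by making $H$ thin and restricting to $\{|f|\le\varepsilon\}$. Every component of $W^+$ meets $W$, so $A-f$ is still constant. All our choices were homotopic to those prescribed by $b^+$, which gives the statement about the marking. ∎

## 6 Handle Slides and the Whitney Move

In this section we show that algebraic operations on the matrix are realized by moves.

**Lemma 6.1.** *Every elementary row or column operation over $\mathbb Z\Pi$ on the matrix of a carried block is realized by moves.*

**Proof.** We add $\pm g$ times the second row to the first, where $g\in\Pi$. By Proposition 4.2 we may assume that the block is reduced of index $2$. Join the circles $A_1$ and $A_2$ to points $q_1,q_2\in\partial P$ by radial arcs in their tubes, away from the $B_j$.

Choose a path in $\mathcal P$ between the images of $q_1$ and $q_2$ which represents $g$ with respect to the chosen lifts. Attach a $1$-handle at $q_1$ and $q_2$. For one of the two orientations of the attaching map, $b$ extends over the handle along this path. So Proposition 5.1 applies.

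Now slide $A_1$ over $A_2$ using a band which follows the radial arcs and the new handle. The middle level has dimension at least three, so a half twist of the band gives either sign. This changes $X$ only in the interior, and it performs the required operation. For columns we use index $n-1$, where the $B_j$ are circles. ∎

**Lemma 6.2.** *Suppose that two edges join the same vertices, have the same label and have opposite incidence signs. Then they can be removed by moves which preserve the other edges with their incidence signs and labels.*

**Proof.** By Proposition 4.2 we may assume that the block is reduced of index $2$ and that the two edges are adjacent at their upper vertex. So the two intersection points bound an arc $\alpha$ in a circle $A_i$ whose interior meets no lower sphere. They lie on a co-oriented hypersurface $B_j\cong S^{n-2}$. Since the signs are opposite, both ends of $\alpha$ lie on the same side of $B_j$. Since $n-2\ge2$, we can join the two points by an arc $\beta\subset B_j$ which avoids the other plumbing discs.

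Push $\beta$ off towards the side containing $\alpha$. Push $\alpha$ off along a normal field which points into $\beta$ at both ends. This sweeps out an annulus in $P$ from $\alpha\cup\beta$ to a circle $c\subset\partial P$. The annulus meets the spheres only in $\alpha\cup\beta$.

The labels agree, so $c$ is null-homotopic in $\mathcal P$. In particular $c$ preserves orientation, and we may frame it in $\partial P$ and attach a $2$-handle. The handle determines a loop in $\operatorname{Fr}(W)$, and $b$ extends over the handle exactly when the image of this loop in $E$ is null-homotopic. That image lies in the kernel of $\pi_1(E)\to\pi_1(\mathcal P)$, which is a quotient of $\pi_1(SO(n))=\mathbb Z/2$.

Let $\tau$ be the diffeomorphism of $P$ which twists the tube over the interior of $\alpha$ by a full rotation of $D^{n-2}$. Replacing the annulus and the framed circle by their images under $\tau$ changes the loop of frames by the generator of $\pi_1(SO(n))$. So for one of the two choices $b$ extends.

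Let $P^+$ be the resulting middle level. The annulus and the core of the handle form a disc with boundary $\alpha\cup\beta$. Push $\alpha$ across this disc and slightly past $B_j$. This isotopy of $A_i$ removes the two intersection points and creates no others. No framing condition is needed, because $A_i$ is one-dimensional.

It remains to check that $W^+$ is a $1$-handlebody. The manifold $P^+$ is a regular neighborhood of the spheres and the disc. Collapsing the disc from $\alpha$ shows that $P^+$ is also a regular neighborhood of the isotoped spheres together with a short arc from $A_i$ to $B_j$. So $W^+$ is a reduced block with one product $1$-handle attached, and this is a $1$-handlebody.

Proposition 5.1 now shows that $L_1$ carries $W^+$. Changing $X$ by the isotopy of $A_i$ is a move, and the lemma follows. ∎

**Proposition 6.3.** *Suppose that $L_1$ carries a block with $v$ critical points. Suppose that elementary row and column operations, and multiplications of rows and columns by elements $\pm g$, bring its matrix to the form $I_r\oplus M'$. Then a Hamiltonian isotopy replaces the graph $S$ by $v-2r$ transverse intersection points. The isotopy is stationary near the rest of $L_0\cap L_1$ and creates no other intersections.*

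**Proof.** Multiplication by $\pm g$ is a change of orientation or lift. So by Lemma 6.1 we may assume that the matrix is $I_r\oplus M'$. Apply Lemma 6.2 as long as possible. Afterwards an entry $0$ is represented by no edges, and an entry $1$ by a single edge. So the reduced block has $r$ components which each contain two critical points joined by one transverse orbit.

By the cancellation theorem [Mi, Theorem 5.4], the block has an admissible Morse function with $v-2r$ critical points. Insert this function using Lemma 2.4. ∎

## 7 Proof of the Main Theorem

By (1) it is enough to find $L_1$ with $\nu(N)$ transverse intersection points.

Choose a handle decomposition of $N$ relative to $\partial_-N$, ordered by index. We may assume that it has one $0$-handle if $\partial_-N$ is empty and none otherwise. Likewise it has one $n$-handle if $\partial_+N$ is empty and none otherwise. Let $C$ be its based chain complex over $\mathbb Z\pi$. Lemma A.1 gives a chain isomorphism
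$$\psi\colon C\oplus G\to D\oplus G'.$$
Here $D$ has total rank $\nu(N)$, and $G$ and $G'$ are sums of complexes $\mathbb Z\pi\xrightarrow{1}\mathbb Z\pi$ lying in degrees $1,\dots,n-1$. Each $\psi_i$ is a product of elementary matrices and diagonal matrices with entries $\pm g$.

We realize $G$ by introducing cancelling pairs of handles. For $2\le i\le n-2$ we realize $\psi_i$ by ordinary handle slides. This is possible also when $n=4$. Indeed, the level below the $i$-handles is connected, its fundamental group surjects onto $\pi$, and the attaching spheres have positive dimension and codimension at least two. We do not realize $\psi_1$ and $\psi_{n-1}$ in $N$.

For $2\le i\le n-2$ each critical point of index $i$ now corresponds to a generator of $D$, a source in $G'$ or a target in $G'$. Order the points of index $i$ with the sources lowest and the targets highest. For $2\le k\le n-1$ we then get disjoint cobordisms $W_k\subset N$, bounded by regular levels, as follows.

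- The lower points of $W_k$ are the targets of index $k-1$. When $k=2$ they are all the points of index $1$.
- The upper points of $W_k$ are the sources of index $k$. When $k=n-1$ they are all the points of index $n-1$.

Each $W_k$ is a block of index $k$ with empty vertical boundary. Let $r_k$ be the number of summands of $G'$ in degrees $k$ and $k-1$. For $2<k<n-1$ the matrix of $W_k$ over $\mathbb Z\pi$ is $I_{r_k}$. For $k=2$ and $k=n-1$, the factors of $\psi_1$ and $\psi_{n-1}$ bring it to $I_{r_k}$ bordered by zeros.

Compose the Morse function with a non-decreasing function which is constant on the range of each $W_k$, has positive derivative elsewhere, and is the identity near $0$ and $1$. On each $W_k$ insert a small multiple of the function from Lemma 2.3, as in the last paragraph of the proof of Lemma 2.4. Let $L_1$ be the graph of the differential of the result.

Then $L_1$ carries every $W_k$, using the identity chart and subtracting a constant from the function. This chart covers all of $\operatorname{int}N$, so the markings factor through one map $\operatorname{int}N\to\mathcal P$. Hence the matrices over $\mathbb Z\Pi$ are the images of those over $\mathbb Z\pi$, and they have the same normal forms.

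Apply Proposition 6.3 to $W_2,\dots,W_{n-1}$ in turn. Each step is stationary near the remaining graphs, so small reduced blocks around those are still carried, with the same matrices. At the end $L_1$ is transverse to the zero section, and the number of intersection points is
$$\operatorname{rank}(D\oplus G')-2\sum_kr_k=\operatorname{rank}D=\nu(N).\qquad∎$$

## Appendix A: A Normal Form for Based Complexes

In this appendix we prove the algebraic statement used in Section 7. The methods are those of [Co], but we need to control the degrees. Put $\Lambda=\mathbb Z\pi$. For a module $V$ let $G_i(V)$ be the complex $V\xrightarrow{1}V$ in degrees $i$ and $i-1$. Let $C$ be as in Section 7.

**Lemma A.1.** *There are a based complex $D$ of total rank $\nu(N)$, sums $G$ and $G'$ of complexes $G_i(\Lambda)$ with $2\le i\le n-1$, and an isomorphism $\psi\colon C\oplus G\to D\oplus G'$, such that each $\psi_i$ is a product of elementary matrices and diagonal matrices with entries $\pm g$.*

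**Proof.** Begin with any $D$ which realizes $\nu(N)$.

*Step 1: trading generators.* Let $i$ be the lowest degree of $D$. Let $V\subset\partial D_{i+1}$ be a submodule of $D_i$ spanned by some of the basis elements. Choose $s\colon V\to D_{i+1}$ with $\partial s=1$. Add $G_{i+2}(V)$, and replace each new basis element $u$ of degree $i+1$ by $u+s(u)$. These elements and $V$ span a based subcomplex $G_{i+1}(V)$. Dividing by it preserves the simple homotopy type. The net effect is to move $V$ from degree $i$ to degree $i+2$, so the total rank is unchanged.

In this way we remove all negative degrees. If $\partial_-N\neq\emptyset$ then $H_0=0$, and we remove degree $0$ as well. Otherwise $H_0=\mathbb Z$. Elementary operations over $\mathbb Z$ then make the basis of $D_0$ map to $(\pm1,0,\dots,0)$, and we trade all but the first element.

The cohomology with coefficients in $\Lambda$ vanishes above degree $n$. In degree $n$ it is zero if $\partial_+N\ne\emptyset$ and infinite cyclic otherwise. So we can treat the dual complex in the same way. This only affects degrees at least $n-2\ge2$. Now $D$ lies in degrees $0,\dots,n$, with $D_0\cong C_0$ and $D_n\cong C_n$.

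*Step 2: splitting.* Let $\varphi\colon C\to D$ be a simple equivalence. If $C_0=\Lambda$, then $\varphi_0(1)\mp1$ is a boundary. So after a chain homotopy and a change of sign we have $\varphi_0=1$. Dually we arrange $\varphi_n=1$.

Put $G=\bigoplus_{i=2}^{n-1}G_i(D_i)$, and extend $\varphi$ by the evident maps $G_i(D_i)\to D$. The extension is clearly onto in every degree other than $1$. It is also onto in degree $1$. Indeed, given $d\in D_1$, choose $c\in C_1$ with $\partial c=\partial d$. The cycle $d-\varphi(c)$ is then the image of a cycle plus a boundary, and all boundaries lie in the image of $G_2(D_2)$.

The kernel is an acyclic complex of stably free modules in degrees $1,\dots,n-1$. So it is contractible, it splits off, and it is a sum of complexes $G_i(V_i)$ with $2\le i\le n-1$ and $V_i$ stably free. Adding summands to $G$ which map to zero, we make each $V_i$ free. This gives an isomorphism $\psi\colon C\oplus G\to D\oplus G'$ with $\psi_0=1$, $\psi_n=1$ and
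$$\sum_i(-1)^i[\psi_i]=0\in\mathrm{Wh}(\pi).$$

*Step 3: the individual torsions.* We may add the same summands to $G$ and $G'$. After doing so, an automorphism of the part of $G'$ in degrees $i$ and $i-1$ changes $[\psi_{i-1}]$ and $[\psi_i]$ by the same class, and this class can be chosen freely. Using $i=2,\dots,n-1$ in turn, we make $[\psi_1]=\dots=[\psi_{n-2}]=0$. Then $[\psi_{n-1}]=0$ as well. After one more stabilization each $\psi_i$ has the required form, by the definition of $\mathrm{Wh}(\pi)$. ∎
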